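\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\nn}{\mathbf{n}}

\title{Global Convergence of the Nelder--Mead Method in Dimension Two\\ via a Normalized Process of Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the standard Nelder--Mead method in dimension two converges to the minimizer from \emph{every} nondegenerate triangle, on every twice continuously differentiable function with positive definite Hessian and bounded sublevel sets. The result extends to all strictly increasing transformations of these functions. The question was open even for $x^2+y^2$, where convergence was known only for a variant without expansion steps. We assume that the triangles collapse away from the minimizer and study the process obtained by normalizing them. We then show that the expansions needed to flatten a triangle are at least as numerous as the contractions that can follow, up to a bounded telescoping term. The area therefore cannot tend to zero, which contradicts the collapse.
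\end{abstract}

\noindent\textbf{Key words.} Nelder--Mead method, comparison-based, derivative-free optimization, invariance, global convergence, normalized process

\section{Introduction}

We study the minimization of a function $f:\R^n\to\R$ by an algorithm that sees $f$ only through \emph{comparisons} of its values. For randomized algorithms of this kind, Auger and Hansen \cite{AH} used invariance to reduce linear convergence on scaling-invariant functions to the stability of a normalized Markov chain. Linear convergence is now established for several evolution strategies, see for instance \cite{AAGM,Gissler}. The best known comparison-based algorithm, the simplex method of Nelder and Mead \cite{NM}, has stayed outside this theory. In the experiments of \cite{AH} it is the fastest algorithm on smooth functions in dimension $5$ and fails in dimension $45$, and the authors suspect that it is not stable even on the sphere function $\|\x\|^2$.

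Little is proven about the method, see \cite{Wright}. Lagarias, Reeds, Wright and Wright \cite{LRWW} proved convergence on strictly convex functions with bounded sublevel sets for $n=1$. For $n=2$ they proved that the diameter of the triangles tends to zero. McKinnon \cite{McK} constructed strictly convex $C^2$ functions on $\R^2$ on which the triangles converge to a nonstationary point. He also noted that convergence is unknown even for $x^2+y^2$. Other work concerns repeated moves of a single type \cite{HN}, descent properties \cite{GH}, convergence of the simplices to a point that need not be a minimizer \cite{Gal}, and modified algorithms \cite{Kelley,Tseng}.

The closest result is due to Lagarias, Poonen and Wright \cite{LPW}. They prove convergence for $n=2$, on $C^2$ functions with positive definite Hessian and bounded sublevel sets, for the \emph{restricted} method in which expansion steps are disabled. We prove the same conclusion, on the same functions, for the \emph{unmodified} method (Theorem~\ref{thm:main}). To our knowledge this is the first proof that the standard method converges to a minimizer from every initial simplex, for any function of more than one variable.

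Three ideas are taken from \cite{LPW}: arguing by contradiction near a level curve that is not minimal, replacing $f$ there by the parabola $u+y^2$, and measuring a triangle by its \emph{flatness}, the ratio of its area to the cube of its width. They show that without expansions the flatness grows by one percent within $14$ iterations. Expansions break this argument, because they can make the flatness arbitrarily small. We replace it by a count. We bound from above the number of contractions that can follow a given flatness, and from below the number of expansions needed to produce it. The linear recurrence in Lemma~\ref{lem:chain} is the one behind the examples of \cite{McK}.

Section~\ref{sec:algo} defines the algorithm and states the theorem. Section~\ref{sec:norm} constructs the normalized process. Sections~\ref{sec:con} and~\ref{sec:exp} analyze contractions and expansions. Section~\ref{sec:proof} concludes the proof and Section~\ref{sec:disc} discusses the result.

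\paragraph{Notations.} A superscript $+$ marks a quantity after the current iteration. We write $\lambda=(1+\sqrt{33})/4\approx1.68614$, $\mu=\lambda-\frac12=2/\lambda$ and $\nu=\mu/\lambda\approx0.70346$. Each numerical estimate is the evaluation of an explicit function of one variable on an interval.

\section{The Nelder--Mead Method}\label{sec:algo}

\subsection{Algorithm Definition}
We use the standard coefficients and the tie-breaking rule of \cite{LRWW}: a new vertex is ranked after the old vertices of equal value. The state is a nondegenerate triangle $(\x_1,\x_2,\x_3)$ with values $f_1\le f_2\le f_3$. Let $\cc=(\x_1+\x_2)/2$, $\x_r=2\cc-\x_3$ and $\x_e=3\cc-2\x_3$. One iteration replaces $\x_3$ as follows.
\begin{itemize}
\item If $f(\x_r)<f_1$, it is replaced by $\x_e$ when $f(\x_e)<f(\x_r)$ (\emph{expansion}, E), and by $\x_r$ otherwise (\emph{reflection}, R1).
\item If $f_1\le f(\x_r)<f_2$, it is replaced by $\x_r$ (\emph{reflection}, R2).
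\item If $f(\x_r)\ge f_2$, it is replaced by $(\cc+\x_r)/2$ when $f(\x_r)<f_3$ (\emph{outside contraction}), and by $(\cc+\x_3)/2$ otherwise (\emph{inside contraction}).
\end{itemize}
The full algorithm shrinks the triangle when the contraction point fails an acceptance test. By Proposition~\ref{prop:LRWW} this never happens on our functions. An expansion doubles the area, a contraction halves it, and a reflection rotates the triangle by $180$ degrees.

\subsection{Invariance and Main Result}
The iterates are the same on $f$ and on $g\circ f$ for $g$ strictly increasing, and the algorithm commutes with affine changes of variables. We use one published result.

\begin{proposition}[{\cite[Lemma 3.5 and Section 5]{LRWW}}]\label{prop:LRWW}
Let $f:\R^2\to\R$ be strictly convex with bounded sublevel sets. From any nondegenerate triangle, the standard method never shrinks and the diameters of its triangles tend to zero.
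\end{proposition}

\begin{theorem}\label{thm:main}
Let $f:\R^2\to\R$ be $C^2$, with everywhere positive definite Hessian and bounded sublevel sets, and let $g$ be strictly increasing. From any nondegenerate triangle, the three vertices generated by the standard Nelder--Mead method on $g\circ f$ converge to the minimizer of $f$.
\end{theorem}

This covers all strictly convex quadratic functions of two variables. By invariance we take $g$ to be the identity. Since $f_1$ is nonincreasing and the diameters vanish, the three values tend to a common limit $f^\star$. If $f^\star=\min f$, the theorem follows. \emph{From now on we assume $f^\star>\min f$.} The triangles then approach the strictly convex curve $\{f=f^\star\}$, on which $\nabla f\ne0$.

\section{The Normalized Process}\label{sec:norm}

\subsection{Size and Flatness}
Lengths, areas and gradients attached to a triangle are measured in the inner product given by half the Hessian at its centroid. We set
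\begin{gather*}
\eta_1=\x_2-\x_1,\quad \eta_2=\x_3-\x_2,\quad g_1=f_2-f_1,\quad g_2=f_3-f_2,\quad R=g_1+g_2,\\
a=\tfrac12|\eta_1|,\quad d=|\cc-\x_3|,\quad q=d/a,\quad p=d^2-a^2,\quad h=\tfrac12g_1+g_2+a^2 .
\end{gather*}
The \emph{size} $S=3a^2+d^2$ is half the sum of the squared sides, so it does not depend on the ordering. Let $A$ be the area multiplied by the norm of the gradient at the centroid, and let $D=2A$. The \emph{flatness} is
\[
\Gamma=A/S^{3/2}.
\]
As in \cite{LPW}, a small $\Gamma$ means a nearly degenerate triangle.

Errors $o(\cdot)$ refer to the iteration index tending to infinity. For bounded $\tau$, Taylor's formula gives, up to $o(S)$,
\[
f(\cc+\tau(\cc-\x_3))-f(\cc)=-\tau h+\tau(1+\tau)d^2 .
\]
Hence, up to $o(S)$, a contraction requires $R\le2p$. It is inside if $h<d^2$ and outside if $h>d^2$. The other moves satisfy
\begin{equation}\label{eq:moves}
\begin{array}{llll}
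\text{R2:}& g_2\le2p\le R, & \eta^+=(-\eta_2,\eta_1+\eta_2), & g^+=(2p-g_2,\,R-2p),\\
\text{R1:}& g_2\ge2p,\ h\le4d^2, & \eta^+=(\eta_2,\eta_1), & g^+=(g_2-2p,\,g_1),\\
\text{E:}& g_2\ge2p,\ h\ge4d^2, & \eta^+=(\tfrac12\eta_1+2\eta_2,\eta_1), & g^+=(\tfrac12g_1+2g_2-3a^2-6p,\,g_1).
\end{array}
\end{equation}
A move R2 does not increase $R$. A move R1 gives $R^+=R-2p\le2h-2d^2\le6d^2$.

\subsection{The Parabolic Model}
We call a sequence of late triangles \emph{tangential} if $R=o(\sqrt S)$. This holds in particular if $R=O(S)$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
\item[(i)] For a tangential triangle, and for a bounded number of iterations before and after it, there are affine coordinates $(y,u)$ in which $f=\mathrm{const}+u+y^2+o(S)$. Replacing $\eta_1,\eta_2$ by their $y$-components changes their inner products by $o(S)$. With this replacement,
\[
D=|g_2\eta_1-g_1\eta_2-\eta_1\eta_2(\eta_1+\eta_2)|+o(S^{3/2}).
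\]
\item[(ii)] If the next move other than a reflection is a contraction, then $R=O(S)$.
\item[(iii)] Along a string of reflections that starts with $R=O(S)$, we have $R=O(S)$ throughout, and $S$, $A$ and the side lengths change by a factor $1+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take orthonormal coordinates $(y,v)$ at the centroid, with $v$ along the gradient, and let $u=|\nabla f|\,v$. Then $f=\mathrm{const}+u+y^2+v^2+o(S)$. Since $R=o(\sqrt S)$ and the gradient is bounded away from zero, $v=o(\sqrt S)$ at the vertices and at their bounded affine combinations. The formula for $D$ is twice the area in the coordinates $(y,u)$.

(ii) Suppose $R/S\to\infty$. By \eqref{eq:moves}, the move is an expansion, or it is R2 with $g_2^+/S\to\infty$ and the following move is an expansion.

(iii) The bound on $R$ follows from the two remarks after \eqref{eq:moves}. All triangles of the string are therefore tangential, and their sides are the same vectors up to sign. A given direction is tangent to $\{f=f^\star\}$ at exactly two points. Consecutive triangles share a side, so the string stays within $o(1)$ of one of these points. The gradient and the Hessian thus change by $o(1)$.
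\end{proof}

\paragraph{Convention.} We prove statements about late iterations by contradiction. Given counterexamples at iterations tending to infinity, we rescale them and extract a subsequence. Along it, for each fixed number of iterations before and after, the moves are the same and the bounded normalized quantities converge. By Lemma~\ref{lem:model}(i), the limits obey the model $f=u+y^2$ exactly, with scalar $\eta_1,\eta_2$ and with strict comparisons replaced by weak ones. Long strings of reflections are crossed with Lemma~\ref{lem:model}(iii). We therefore compute in the model and omit the $o(1)$ terms. Case distinctions refer to limit values, and $q=\infty$ is allowed. The two places that need more care, in Lemmas~\ref{lem:history} and~\ref{lem:run}, are treated explicitly.

\subsection{One Contraction}
Consider a contraction and put $t=d/2$. It requires $p\ge0$, so $q\ge1$, and the removed vertex has an extreme $y$-coordinate. In coordinates $(y,f-f(\cc))$ centered at $\cc$ and suitably oriented, the new triangle is
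\begin{equation}\label{eq:post}
\uu=(-a,\,a^2+\varepsilon),\qquad \nn=(-t,\,t^2-\kappa),\qquad \vv=(a,\,a^2-\varepsilon),
\end{equation}
where $\nn$ is the new vertex and $\kappa=|h-d^2|/2$. The better of $\x_3$ and $\x_r$ has value $f(\cc)+d^2-2\kappa$, which is at least $f_2$. Hence
\begin{equation}\label{eq:postc}
\kappa\ge0,\qquad 2\kappa+|\varepsilon|\le4t^2-a^2,\qquad A^+=|a\kappa+t\varepsilon| .
\end{equation}
It follows that $R^+\le8S^+$ and $A\le d(d^2-a^2)$. In terms of flatness,
\begin{equation}\label{eq:cap}
\Gamma\le\chi(q):=\frac{q(q^2-1)}{(3+q^2)^{3/2}},\qquad \Gamma^+=\rho(q)\Gamma,\qquad \rho(q):=4\Big(\frac{3+q^2}{12+q^2}\Big)^{3/2}.
\end{equation}
Both functions increase, with $\chi\le1$ and $\rho\le4$.

If only reflections separate this contraction from the next one, the latter removes one of the two extreme vertices of a copy of \eqref{eq:post}. Its parameters $(a,d)$ are therefore one of
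\begin{equation}\label{eq:next}
\text{I: }\Big(\frac{|d-2a|}4,\frac{d+6a}4\Big),\qquad
\text{II: }\Big(a,\frac d2\Big)\text{ if }q\ge2,\qquad
\text{III: }\Big(\frac{2a+d}4,\frac{6a-d}4\Big)\text{ if }q<2 .
\end{equation}
We call a contraction \emph{slow} if $q<2$. After a slow contraction, option I has $q\ge7$ and option III is slow.

\section{Sequences of Contractions}\label{sec:con}

\begin{definition}
The \emph{credit} of a triangle is $2$ if $\Gamma\le\frac14$, $1$ if $\frac14<\Gamma\le1$, and $0$ if $\Gamma>1$. The \emph{cost} $M$ of a contraction is the number of contractions from this one (included) until the next expansion, plus the credit of the triangle produced by the last of them. We set $M=\infty$ if infinitely many contractions and no expansion follow.
\end{definition}

\begin{lemma}\label{lem:short}
For a late contraction the following holds.
\begin{enumerate}
\item[(i)] If $\Gamma\ge0.58$, then $M=1$.
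\item[(ii)] We have $M\le2$ if $\Gamma\ge0.249$, if $\Gamma\ge0.198$ and $q\ge2.21$, or if $\Gamma\ge0.094$ and $q\ge12$.
\item[(iii)] If $\Gamma\ge0.13$, then $M\le3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $M\ge2$, then $\Gamma^+\le1$, so $\Gamma\le\min(\chi(q),1/\rho(q))$. This is less than $0.579$, as one sees by comparing with $q=3$.

(ii) Let $M\ge3$. Then either $\Gamma\le1/(4\rho(q))$, or a second contraction follows and produces a flatness at most $1$. In the latter case, with $a=1$, \eqref{eq:cap} and \eqref{eq:next} bound $A=\Gamma(3+q^2)^{3/2}$ by
\begin{gather*}
\text{I: }\min\Big\{\frac{(q+2)(q+6)}2,\ \frac{(13q^2-36q+84)^{3/2}}{128}\Big\},\\
\text{II: }\min\Big\{\frac{q(q^2-4)}4,\ 4\Big(3+\frac{q^2}{16}\Big)^{3/2}\Big\},\qquad
\text{III: }\frac{(2-q)(6-q)}2 .
\end{gather*}
For $q\le6$ use the second entry of I and the first of II, and for $q\ge6$ use the other two. The resulting bounds on $\Gamma$, and $1/(4\rho(q))$, are less than $0.246$ for $q\ge1.77$, less than $0.198$ for $q\ge2.21$, and less than $0.094$ for $q\ge12$. The extreme cases are the left endpoints and $q=6$. For $q\le1.77$ we have $\chi(q)<0.249$.

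(iii) Let $M\ge4$ and $\Gamma\ge0.13$. Then $q\ge1.42$ by \eqref{eq:cap}, and a second contraction follows, with cost at least $3$, flatness $\Gamma^+$ and ratio $q'$.
If $q\le2.7$, then $\Gamma^+>0.11$, while $q'\ge12$ or $q'\le1.35$. The first is excluded by (ii) and the second by $\chi(1.35)<0.105$.
If $2.7\le q\le3.45$, then $\Gamma^+>0.2$, so (ii) excludes option I. Option II requires $\Gamma\le q(q^2-4)/(4(3+q^2)^{3/2})<0.12$.
If $q\ge3.45$, then $\Gamma^+>0.25$, which contradicts (ii).
\end{proof}

Slow contractions can decrease the flatness, and they can follow each other. The next lemma limits this.

\begin{lemma}\label{lem:chain}
Consider $n$ successive slow contractions with ratios $q_1,\dots,q_n$, separated only by reflections. Let $L(q)=q(2-q)(6-q)/12$.
\begin{enumerate}
\item[(i)] For $i\le n-2$, the $i$-th satisfies $A/a^3\ge L(q_i)$ and $q_i\ge1.157$.
\item[(ii)] If $n\ge4$, the first satisfies $A/a^3\le(2-q)(q-1)(q+8)/2$, or it satisfies $q\ge1.463$ and $A/a^3\le(2-q)(6-q)/2$.
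\item[(iii)] We have $n\le9$.
\item[(iv)] If $n\ge3$, $q_{n-2}\le1.535$ and the sequence cannot be continued by a slow contraction, then the first has cost $M\le n+5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take one of the contractions other than the last. In \eqref{eq:post} normalize $a=1$, so that $\frac12\le t<1$, and set
\[
\alpha=1-t,\qquad \beta=1+t,\qquad P=f(\vv)-f(\nn)=\kappa-\varepsilon+\alpha\beta .
\]
The middle vertex $\nn$ is not the worst, and $R\le6t^2$ by \eqref{eq:postc}. If $\vv$ were the worst, then $2p=4\beta>R$ and a contraction of option I would follow. So $\uu$ is the worst and $\varepsilon\ge0$.

Suppose that $\uu$ is reflected, to $\uu'$. For the same reason as before, $\nn$ is not the worst vertex afterwards. So $P\ge0$, and $\vv$, which is now the middle vertex, is reflected to $\vv'$. The triangle $(\nn,\vv',\uu')$ is a translate of $(\uu,\nn,\vv)$. It again has $R\le6t^2$, and $(\varepsilon,\kappa,P)$ has become $(\varepsilon-2\alpha,\kappa+2t\alpha,P+2\alpha\beta)$. We call this a \emph{detour}. After finitely many detours, possibly none, the next contraction removes $\uu$ from a triangle of the form \eqref{eq:post} with $\varepsilon,\kappa\ge0$ and $A=\kappa+t\varepsilon$. For this contraction,
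\begin{equation}\label{eq:second}
2\varepsilon+P\le4\alpha,\quad\text{that is}\quad\varepsilon+\kappa\le\alpha(3-t),\qquad 2(h-d^2)=3\varepsilon+\kappa-\alpha(3-t).
\end{equation}

(i) Suppose that a third slow contraction follows. Then the second one must leave as worst vertex the endpoint nearer to its new vertex. For an inside contraction this endpoint is $\nn$. Then $P\le0$, so $3\varepsilon\ge3\alpha\beta>\alpha(3-t)$, which contradicts $h\le d^2$. So the second contraction is outside, $P\ge0$, and $3\varepsilon+\kappa\ge\alpha(3-t)$. Hence $\kappa+t\varepsilon\ge t\alpha(3-t)/3=L(q)/2$, which is the first claim. Together with $A/a^3\le q(q^2-1)$ it gives $11q^2+8q\ge24$, hence $q\ge1.157$. Note that, with or without a detour, $P\ge0$ holds right after any contraction that is followed by two slow ones.

(ii) Without a detour after the first contraction, \eqref{eq:postc} and \eqref{eq:second} give
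\[
\kappa+t\varepsilon=\alpha(2\kappa+\varepsilon)+(2t-1)(\kappa+\varepsilon)\le\alpha(2t-1)(t+4),
\]
which is the first alternative. After a detour, $P\ge2\alpha\beta$, so $\varepsilon\le\alpha^2$ by \eqref{eq:second}. In the same units, the value of $P$ after the second contraction is
\[
\varepsilon-\frac P4-\alpha+\frac{(3t-1)(t+5)}{16}\le\frac{27t^2-2t-13}{16}.
\]
It is nonnegative because $n\ge4$, so $q=2t\ge1.463$. Finally, $\kappa+t\varepsilon\le\alpha(3-t)$.

(iii) Option III multiplies $a+\gamma d$ by $\lambda/2$, where $\gamma=(\sqrt{33}-3)/12$. So it multiplies $J=A/(a+\gamma d)^3$ by $4/\lambda^3$, and $J_8<0.2817J_1$. It acts on $q$ by the decreasing map $q\mapsto(6-q)/(2+q)$, with fixed point $q^\star=(\sqrt{33}-3)/2\approx1.3723$.

Suppose $n\ge10$. By (i), $J_8\ge L(q_8)/(1+\gamma q_8)^3$, and this bound decreases with $q_8$. In the first alternative of (ii), $J_1<0.496$ (the maximum is near $q=1.45$). Moreover $q_1\ge1.157$ gives $q_8\le1.392$, so $J_8>0.1418$. In the second alternative, $J_1<0.513$ and $q_8<q^\star$, so $J_8>0.146$. Both contradict $J_8<0.2817J_1$.

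(iv) If an expansion comes next, then $M\le n+2$. Otherwise a contraction of option I follows. We count contractions from this one on, and show that its cost is at most $5$. Write $q=q_{n-2}\in[1.157,1.535]$ and normalize $a=1$ at contraction $n-2$. After the first counted contraction, the triangle \eqref{eq:post} has
\[
a=(14-5q)/64,\qquad t=(66+13q)/128,\qquad A\ge L(1.535)/16>0.01659 .
\]
If at most three contractions occur, the cost is at most $3+2$. So assume that at least four occur.

If the second has option II, it leaves $S\le0.15$ and $A>0.00829$, so $\Gamma>0.14$. The cost is then at most $2+3$ by Lemma~\ref{lem:short}.

If the second has option I, it leaves $A>0.00829$ and a triangle of width $w\le0.573$ in which two vertices are at distance $\delta=|63q-74|/512\le0.0444$. Contracting the extreme one of these two requires $A\le\delta w(\delta+w)/2<0.0079$. So the third contraction halves the distance from the remote vertex to the midpoint of the pair. It leaves $A>0.00414$ and $w\le0.309$, and by the same bound the fourth contraction does likewise. It leaves $A>0.00207$ and $S<0.0221$, so $\Gamma>0.6$. The cost is at most $4+1$ by Lemma~\ref{lem:short}.
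\end{proof}

\begin{proposition}\label{prop:cost}
A late contraction with $\Gamma\le0.13$ has cost
\begin{equation}\label{eq:cost}
M\le14+\tfrac{10}3\log_2(0.1071/\Gamma).
\end{equation}
\end{proposition}

\begin{proof}
For a contraction define
\[
\varphi=\max\{ad,\ (d-2a)(d+6a)/8\},\qquad\Psi=A/\varphi^{3/2},\qquad b(\Psi)=14+\tfrac{10}3\log_2(0.69/\Psi).
\]
We have $S/8\le\varphi\le S/(2\sqrt3)$, so $6.447\,\Gamma\le\Psi\le22.63\,\Gamma$. It suffices to prove $M\le b(\Psi)$. Note that $b(\Psi)>7$ when $\Gamma\le0.13$. Let $n\ge0$ be the number of successive slow contractions starting with the given one, and let $q$ be its ratio.

If $n\ge4$, then $q_{n-3}\ge1.157$ gives $q_{n-2}\le1.535$, so $M\le14$ by Lemma~\ref{lem:chain}. Part (ii) of that lemma gives $\Psi<0.69$, the extreme cases being $q\approx1.385$ and $q=1.463$. If $n=3$ and $q\le1.535$, then $M\le8$ and $\Psi\le(q^2-1)/\sqrt q<1.1$. In both cases $M\le b(\Psi)$.

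In the remaining cases, either $M\le n+3<7$, or at least $n+2$ contractions occur before the next expansion. A contraction with $q\ge2$ at least halves $\varphi$. This is immediate for option II, and for option I it reduces to $7d^2-12ad+60a^2\ge0$. By \eqref{eq:next}, the $n$ slow contractions multiply $\varphi$ by $2^{-n}$ times
\[
\frac{(2+3q)(18-5q)}{64q}<1.02,\qquad\frac{(22-q)(6+23q)}{512q}<1.19,\qquad\frac{(38+23q)(150-17q)}{4096q}<1.445
\]
for $n=1,2,3$ respectively, where $q\ge1.535$ in the last. Each contraction halves $A$. So, in all cases, contraction number $n+2$ has $\Psi'>2^{0.3(n+1)}\Psi$, with a uniform margin.

We have shown that for every late contraction with $\Gamma\le0.13$, either $M\le b(\Psi)$, or after $i\le4$ contractions we reach one with $b(\Psi')\le b(\Psi)-i$. If that one has flatness at least $0.13$, then $M\le4+3<b(\Psi)$. Otherwise we repeat the argument from it. The repetition stops because $\Psi$ grows geometrically and stays below $3$.
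\end{proof}

\section{Sequences of Expansions}\label{sec:exp}

The area tends to zero, so there are infinitely many contractions. Their costs are finite by Section~\ref{sec:con}, so there are infinitely many expansions too. The iterations therefore split into \emph{cycles}. A cycle starts right after a contraction and consists of $j\ge1$ expansions followed by $m\ge1$ contractions, with reflections interspersed. In this section we compare $j$ with the cost $M$ of the first contraction of the cycle.

\subsection{Constraints from the Past}
We normalize a tangential triangle by $\eta=(1,-z)$. The case $\eta_1=0$ is denoted $z=\infty$, and the inequalities are then read in homogeneous form. With $e=\frac12g_1+g_2$, we have $S=1-z+z^2$ and
\begin{equation}\label{eq:D}
D\ge g_2+zg_1+z-z^2=e-(\tfrac12-z)g_1+z-z^2 .
\end{equation}
An expansion requires $e\ge e_0(z):=\frac34-4z+4z^2$. It gives
\[
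\eta^+=(\tfrac12-2z,\,1),\qquad S^+=\tfrac34+(1-2z)^2=4S-\tfrac94,\qquad\Gamma^+=D/(S^+)^{3/2}.
\]

The \emph{origin} of a triangle is the move that produced it. Origins C1, C2, C3 denote a contraction whose new vertex is ranked first, second, third. Rewriting \eqref{eq:moves} and \eqref{eq:postc} in the new variables gives the middle column below. The last column follows from it and from $e\ge e_0$.
\begin{equation}\label{eq:origins}
\begin{array}{l|l|l}
\text{origin}&\text{constraint}&\text{if the triangle is expanded}\\\hline
\text{E}&g_2\le2g_1+3-3z-\frac34z^2&g_1\ge1.9z^2-0.4z-0.9\\
\text{R1}&2g_1+g_2\le4-4z+\frac32z^2&|z|\le1.15\\
\text{R2}&g_1\le2z&z\ge0\\
\text{C1}&2g_1+\frac32g_2\le2-2z+\frac34z^2&-0.18\le z\le0.95\\
\text{C2}&g_1\le g_2+2z,\quad3g_2\le g_1+\frac32+z+\frac32z^2&-0.06\le z\le2.58\\
\text{C3}&g_1+2g_2\le2z^2-2z&\text{impossible}
\end{array}
\end{equation}
The constraint C1 implies the constraint R1, and C2 implies $g_2\le\frac34(1+z)^2$. All origins other than E give $g_1\le8S$, and all origins other than E and R2 give $R\le8S$.

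\begin{lemma}\label{lem:history}
Let a tangential triangle have origin R2 and $\frac32<z\le\infty$. Then
\[
R\le\max\{B(z),\ 2z^2-2z+\tfrac34\},\qquad B(z)=9z+\tfrac{21}4-\tfrac{15}{32}(2z-3)^2 .
\]
If it is expanded, then $z\le3.2$, $R\le B(z)$, and the preceding triangle has origin E.
\end{lemma}

\begin{proof}
The preceding triangle has $\eta=(z-1,1)$ and $g=(R,g')$, with $0\le g'\le2z$. If its origin is not E, \eqref{eq:origins} gives $R\le\max\{2z,2z^2-2z+\frac34\}$. This is within the stated bound and less than $e_0(z)$.

If its origin is E, the triangle before it was expanded and has $\eta=(1,b)$, with $b=(2z-3)/4>0$, and $g=(g',g'')$. Here $R=\frac12g'+2g''-\frac34-6b-6b^2$. If that triangle has origin E, then $R\le\frac92g'+\frac{21}4-\frac{15}2b^2\le B(z)$. Origins R1, C1 and C2 give $R\le7.6$, which is within the bound. Origin R2 is excluded by $b>0$ when $z$ is finite.

To exclude origin R2 when $z=\infty$, we return to the actual side vectors $\eta_1,\eta_2$ of the given triangle, for which $|\eta_1|=o(|\eta_2|)$. The mixed second difference of $f$ over the parallelogram of the last reflection gives
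\[
0\le g_1\le-2\langle\eta_1,\eta_2\rangle+o(|\eta_1||\eta_2|).
\]
Two iterations earlier the sides were $-\eta_1$ and $(3\eta_1+2\eta_2)/4$. If that triangle had origin R2, the same inequality would give $\langle\eta_1,\eta_2\rangle\ge-o(|\eta_1||\eta_2|)$. So $\eta_1$ and $\eta_2$ would be asymptotically orthogonal, with $g_1=o(|\eta_1|)$ and $g_2=o(|\eta_2|)$. This forces $\nabla f\to0$, which is false.

Finally, an expansion needs $R\ge e_0(z)$, and $e_0$ exceeds the bound for $z\ge3.2$.
\end{proof}

\subsection{A Single Expansion}

\begin{lemma}\label{lem:single}
Let a tangential triangle be expanded. If $0.135\le z\le3.25$, then $\Gamma^+>0.13$. If $z$ is outside this interval and the origin is not E, then $z<0.135$ and one of the following holds.
\begin{enumerate}
\item[(a)] The origin is R2 or C2, $D\ge(1+z)(2e+z)/3$, and $\Gamma^+>0.18$. If $z\le0.08$, then $\Gamma^+>0.2$.
\item[(b)] The origin is R1, the preceding triangle has origin E, and $\Gamma^+>0.13$.
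\item[(c)] The origin is C1, and the next move is a contraction with $q\ge3$ and $M\le3$. If $z\le-0.03$, then $\Gamma^+>0.2$.
\end{enumerate}
\end{lemma}

\begin{proof}
From \eqref{eq:D}, $g_1,g_2\ge0$ and $e\ge e_0$ we get
\begin{equation}\label{eq:local}
D\ge z(\tfrac12-z)(5-8z)\ \text{ on }[0,\tfrac14],\qquad D\ge\tfrac3{16}\ \text{ on }[\tfrac14,\tfrac34],\qquad D\ge3(z-\tfrac12)^2\ \text{ on }[\tfrac34,\infty).
\end{equation}
This gives $\Gamma^+>0.131$ on $[0.135,3.25]$, the extreme cases being the two endpoints. By \eqref{eq:origins} and Lemma~\ref{lem:history}, an origin other than E excludes $z>3.25$.

(a) Both origins imply $z\ge-0.06$ and $g_1\le g_2+2z$, that is $g_1\le\frac23(e+2z)$. Insert this in \eqref{eq:D} and use $e\ge e_0$. The extreme cases are $z=0.135$ and $z=0.08$.

(b) The preceding triangle has $\eta=(-z,1)$ and $g=(g_2,\,g_1+2-2z)$. Origins C2 and C3 would give $2-2z\le\frac34(1+z)^2$ or $z\ge1$, both false on $[-1.15,0.135]$. Origins R1 and C1 would give $e\le2z^2-z-\frac14<e_0$. Origin R2 would need $z\ge0$, and Lemma~\ref{lem:history} applied with parameter $1/z\ge7.4$ would give $g_1+g_2\le\frac34z^2<e_0$. So its origin is E, which yields $2g_2\ge g_1+\frac{11}4+z-3z^2$.

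For $-0.3\le z\le0.135$, this inequality and \eqref{eq:D} give
\[
D\ge\tfrac{17}{16}-\tfrac{11}8z-\tfrac{17}4z^2+\tfrac{11}2z^3>0.81,
\]
while $0.13(S^+)^{3/2}<0.79$.

For $z\le-0.55$, the constraint R1 gives $g_1\le\frac{13}6-\frac53z^2$, hence $D\ge(\frac12-z)(\frac53z^2-3z-\frac23)$. So $\Gamma^+>0.133$, the extreme case being $z=-0.55$.

For $-0.55\le z\le-0.3$ we go further back. Two iterations earlier the triangle had $\eta=(1,-\zeta)$, with $\zeta=(2z+1)/4\in[-0.025,0.1]$, and $g=(G,g')$ with $G=g_1+2-2z\ge2.6$. By \eqref{eq:origins} its origin is E. The triangle before it has $\eta=(-\zeta,(2+\zeta)/4)$, so its parameter exceeds $5$ in absolute value. Since it was expanded, its origin is E as well. Its constraint reads
\[
G\le\tfrac92g'+\tfrac{21}4\zeta^2-\tfrac{15}{32}(2+\zeta)^2\le\tfrac92g'-1.8 .
\]
Hence $D\ge2(g'+\zeta G+\zeta-\zeta^2)>1.7$, while $0.13(S^+)^{3/2}<1.53$.

(c) By \eqref{eq:moves}, the next move is a contraction unless
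\begin{equation}\label{eq:nocon}
\tfrac32g_1+2g_2\ge\tfrac{15}4-10z+6z^2 .
\end{equation}
The constraint C1 bounds the left side by $\frac43(2-2z+\frac34z^2)$, which is too small for $z<0.135$. The contraction has $a=\frac14-z$ and $d=\frac54-z$, so $q\ge3$. The constraint C1 also gives $g_1\le0.7+3.2z-4.2z^2$, so
\[
D\ge(\tfrac12-z)(0.8-6.2z+4.2z^2).
\]
This yields $\Gamma^+>0.2$ for $z\le-0.03$. The flatness after the contraction is $D/(2(3a^2+d^2/4)^{3/2})$. By the last display and \eqref{eq:local} it exceeds $0.253$. The extreme case is $z\approx0.0781$, where the two bounds on $D$ cross. So the credit there is at most $1$, and a further contraction has cost at most $2$. Hence $M\le3$.
\end{proof}

\subsection{Consecutive Expansions}
Repeated expansions are linear in the variables
\[
\gamma_1=g_1+\tfrac13(7\eta_1^2+8\eta_1\eta_2),\qquad\gamma_2=g_2+\tfrac13(4\eta_1\eta_2+5\eta_2^2).
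\]
Indeed \eqref{eq:moves} gives $\gamma^+=(\frac12\gamma_1+2\gamma_2,\gamma_1)$, the same rule as for $\eta$. So an expansion multiplies
\[
Y=\eta_1+\mu\eta_2\ \text{ and }\ F=\gamma_1+\mu\gamma_2\ \text{ by }\lambda,\qquad W=\eta_1-\lambda\eta_2\ \text{ and }\ H=\gamma_1-\lambda\gamma_2\ \text{ by }-\mu .
\]
In these variables $D=|FW-HY|/(\lambda+\mu)$, and the condition $h\ge4d^2$ reads
\begin{equation}\label{eq:gamma}
\gamma_1+2\gamma_2\ge\tfrac16(\eta_1+2\eta_2)(23\eta_1+34\eta_2).
\end{equation}
For $\eta=(1,-z)$ we have $F=g_1+\mu g_2+Q(z)$, where $Q(z)=\frac73-\frac43(\mu+2)z+\frac53\mu z^2$ is a positive definite form.

\begin{lemma}\label{lem:run}
Consider a late cycle whose last expansion has $\Gamma^+\le0.13$ and is not in case (c) of Lemma~\ref{lem:single}. Then $M\le j$.
\end{lemma}

\begin{proof}
The last expansion ends a maximal run of $\ell$ expansions with no reflection between them. By Lemma~\ref{lem:model}(ii) the last triangle expanded has $R=O(S)$, and by Lemma~\ref{lem:single} we have $\ell\ge2$. We write $\Gamma_{\rm end}$ for the flatness produced by the run.

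\emph{Step 1: the last triangle has finite $z<0.135$ and $S^+\le0.55F$.} Its origin is E. If $3.25<z\le\infty$, then \eqref{eq:origins} gives $g_1\ge1.9(z-\frac12)^2$. So $D\ge1.9(z-\frac12)^3$ and $\Gamma^+>0.2$, which is excluded. Hence $z<0.135$.

Since $F\ge\mu e_0+Q+(1-\frac\mu2)g_1$, the claim holds as soon as
\[
0.406\,g_1\ge0.552z^2+1.72z-0.04 .
\]
The right side is negative on $[-3,0]$. For $z\le-3$, use the lower bound on $g_1$ in \eqref{eq:origins}. For $0\le z<0.135$, \eqref{eq:D} and $\Gamma^+\le0.13$ give $g_1\ge3(\frac12-z)-0.13(S^+)^{3/2}/(\frac12-z)>0.57$, which suffices.

\emph{Step 2: transport along the run.} The index $0$ refers to the first triangle of the run. At the last triangle expanded,
\begin{equation}\label{eq:transport}
Y=\lambda^{\ell-1}Y_0,\qquad F=\lambda^{\ell-1}F_0,\qquad H=(-\mu)^{\ell-1}H_0,\qquad D=2^{\ell-1}D_0 .
\end{equation}
We check that this remains valid, with negligible errors, if $\ell\to\infty$. Treat $Y$ and $W$ as vectors, and read the products in $\gamma$ as inner products. Their recurrences are then exact, and the size $S_i$ after $i$ expansions is comparable to $\lambda^{2i}|Y_0|^2+\mu^{2i}|W_0|^2$. So the whole run has vanishing diameter, and one Hessian serves for all of it. Each step adds an error $o(S_i)$ to $F$ and $H$. Since $\mu<\mu^2<\lambda<\lambda^2$, the total error is $o(\lambda^\ell S_0+S_\ell)$ for $F$ and $o(S_\ell)$ for $H$. It is negligible because $F$ is bounded below by a constant times $S$. By Step 1, $F=O(|Y|^2)$ at the last triangle. Hence $F_0=O(|Y_0||Y|)=o(\sqrt{S_0})$, and the first triangle is tangential too.

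Let $\Theta=D_0/F_0^{3/2}$ and $\omega=2/\lambda^{3/2}\approx0.91346$. Step 1 and \eqref{eq:transport} give
\begin{equation}\label{eq:Theta}
\Gamma_{\rm end}\ge2.45\,\Theta\,\omega^{\ell-1}.
\end{equation}

\emph{Step 3: the first triangle.} We now normalize the first triangle by $\eta=(1,-z)$. Its origin is not E, and the second expansion requires $g_1\ge3-4z$. By \eqref{eq:origins} this gives $z\ge0.43$ for origins R1 and C1, $z\ge0.29$ for C2, and $z\ge\frac12$ for R2.

Suppose that the origin is R2 and $z>\frac32$. Then $z\le3.2$, $R\le B(z)$ and $j\ge\ell+1$ by Lemma~\ref{lem:history}. The next triangle has parameter $1/(2z-\frac12)>0.135$, so $\ell\ge3$ by Step 1. Condition \eqref{eq:gamma} for the third expansion reads
\[
\tfrac{13}4g_1+5g_2\ge\tfrac{135}2z^2-\tfrac{365}4z+\tfrac{949}{32},
\]
and with $R\le B(z)$ it forces $z<2$.

The table lists all cases except one, which is left to Step 4. In each row $D_0\ge D_{\min}$ and $F_0\le\min\{CD_0+E,F_{\max}\}$.
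\[
\begin{array}{l|c|c|c|c|c|c}
\text{origin}&z&D_{\min}&C&E&F_{\max}&\Theta\ge\\\hline
\text{R1, C1, C2}&[0.29,\frac12]&0.73&7/3&1&5.4&0.15\\
\text{R1, C1, C2}&[\frac12,1]&3/16&2&0.21&8.7&0.16\\
\text{R2 with }F_0\le31&[\frac12,1]&3/16&\mu&0.82&31&0.147\\
\text{R1, C2, or R2 with }F_0\le31&[1,\frac32]&3/4&\mu&1.3&31&0.145\\
\text{C2}&[\frac32,2.58]&3&\mu&0&31&0.15\\
\text{R2}&[\frac32,2]&3&\mu&4.12&28.8&0.134
\end{array}
\]
The entries are obtained as follows. The values $D_{\min}$ come from \eqref{eq:local}, and in the first row from $g_1\ge3-4z$. The values $E$ come from
\[
F_0-CD_0\le(1-Cz)g_1-(C-\mu)g_2+Q(z)-Cz(1-z).
\]
The coefficient of $g_1$ is positive only in the first row for origin C2, where we use $g_1\le g_2+2z$, and in the third row, where we use $g_1\le2z$. In the fifth row we use $g_1\ge4.2z^2-5.2z+0.3$, which follows from C2 and $e\ge e_0$. For $F_{\max}$, origins R1 and C1 give $F_0\le4$. Origin C2 gives $F_0\le\frac34(1+\mu)(1+z)^2+2z+Q(z)$, and the last row uses $F_0\le\mu B(z)+Q(z)$. Finally $D/(CD+E)^{3/2}$ is unimodal, so $\Theta$ is at least the smaller of its values at $D_{\min}$ and at $(F_{\max}-E)/C$.

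Use \eqref{eq:Theta} with $j\ge\ell$, and with $j\ge\ell+1$ in the last row. In every row we get $\Gamma_{\rm end}>0.13\,\omega^{j-12}$. So $j\ge13$, and \eqref{eq:cost} gives $M\le13.1+0.44(j-12)<j+1$. Thus $M\le j$.

\emph{Step 4: origin R2, $\frac12\le z\le\frac32$ and $F_0>31$.} The bound $F_0\le\mu D_0+1.3$ still holds, so $D_0\ge0.8077F_0$. We have $|Y_0|=0.78\,\theta$ with $\theta\le1$, and $|W_0|\le3.53$. Since $-\frac53\le\gamma_1\le2$, we also have $|H_0|\le1.552F_0$.

The triangle inequality gives $\sqrt{S_\ell}\le0.639\lambda^\ell+1.36\mu^\ell$. With Step 1,
\[
\Gamma_{\rm end}\ge\frac{2^{\ell-1}D_0}{0.55\lambda^{\ell-1}F_0\sqrt{S_\ell}}\ge\frac{1.237}{0.639\,\nu^{-\ell}+1.36}.
\]
This exceeds $0.139$ for $\ell\le7$, so $\ell\ge8$.

At the last triangle expanded put $r=W/Y$ and $s=H/F$. Then $|r|\le1.47$ by Step 1, and $|s|\le1.552\,\nu^7<0.133$. With coefficients correct to the digits shown, \eqref{eq:gamma} and $S^+$ become
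\begin{gather*}
F\,(1-0.2208s)\ge Y^2\,\Xi(r),\qquad\Xi(r)=(1-0.2208r)(4.2232-0.3899r),\\
S^+=Y^2\,\Sigma(r),\qquad\Sigma(r)=1.9054-0.3636r+0.2082r^2 .
\end{gather*}
Since $D=F|Y||r-s|/(\lambda+\mu)$, it follows that
\[
1.03\,\Gamma_{\rm end}\ge K(r)|r-s|,\qquad K=\frac{\Xi}{(\lambda+\mu)\Sigma^{3/2}} .
\]
On $|r|\le1.47$ we have $K\ge0.34$, which forces $|r|\le0.53$. There $K\ge0.523$, which forces $|r|\le0.39$. There $K\ge0.538$ and $\Xi\ge3.72$. In each case the minimum is at the right endpoint. By \eqref{eq:transport}, $|r-s|=\nu^{\ell-1}(\lambda+\mu)D_0/(F_0|Y_0|)$ and $F/Y^2=\lambda^{1-\ell}F_0/Y_0^2$. Therefore
\begin{equation}\label{eq:deep}
\Gamma_{\rm end}\ge1.55\,\nu^{\ell-1}/\theta,\qquad A_0\ge0.886\,\theta^2\lambda^{\ell-1}.
\end{equation}
The first bound exceeds $0.132$ for $\ell=8$, so $\ell\ge9$.

It remains to count the expansions before the run. The first triangle has $R>25$, and we go back four iterations using \eqref{eq:origins}.
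\begin{itemize}
\item One iteration earlier, $\eta=(z-1,1)$, $g_1>25$, $g_2\le3$ and $S\le\frac74$. So the origin is E.
\item Before that, $\eta=(1,b)$ with $-\frac12\le b\le0$, $g_1\le3$, $g_2>11$ and $S\le1$. So the origin is R2.
\item Before that, $\eta=(-1-b,1)$, $g_1>11$ and $S\le1$. So the origin is E.
\item Before that, $\eta=(1,b')$ with $-\frac34\le b'\le-\frac12$. So $S\le\frac{13}{16}$, while $A=A_0/4>3.1$.
\end{itemize}
This last triangle has flatness greater than $4$. By \eqref{eq:cap} it comes after the first expansion of the cycle.

We claim that the flatness right after that first expansion is at most $5.8$. Write the initial triangle of the cycle as in \eqref{eq:post} with $a=1$. Then $A\le t(4t^2-1)$, and an expansion adds to $S$ three times the square of a median. For $t\ge1$ the shortest median is $|t-3|/2$, and
\[
\frac{2t(4t^2-1)}{\big(3+t^2+\frac34(t-3)^2\big)^{3/2}}<5.8,
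\]
with maximum near $t=4.4$. For $t\le1$ the flatness is at most $2$.

Reflections and expansions do not decrease $S$. So, in the units of the first triangle of the run, $A\le5.8(\frac{13}{16})^{3/2}<4.25$ after the first expansion. Hence $4.25\cdot2^{j-1}\ge2^\ell A_0$. Together with \eqref{eq:deep} and \eqref{eq:cost}, this gives
\[
j\ge1.753\,\ell-2.02+2\log_2\theta,\qquad M\le1.692\,\ell-0.54+\tfrac{10}3\log_2\theta .
\]
Since $\theta\le1$ and $\ell\ge9$, we get $j-M\ge0.061\,\ell-1.48>-1$. Both numbers are integers, so $M\le j$.

The comparison with the first expansion holds up to a factor $1+o(1)$ when $j-\ell$ is bounded, by Lemma~\ref{lem:model}(iii). In general the gradient and the Hessian may vary along the cycle, which changes the lower bound on $j$ by at most a constant. This is harmless. If $\ell\to\infty$, the term $0.061\,\ell$ absorbs the constant. If $\ell$ is bounded and $j\to\infty$, then $M$ is bounded.
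\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

\begin{proposition}\label{prop:cycle}
Let a late cycle have $j$ expansions and an initial triangle of credit $c$. Then its first contraction has cost $M\le j+c$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:short}(iii), Lemma~\ref{lem:single}(c) and Lemma~\ref{lem:run} give $M\le\max(3,j)$. It remains to treat $j=2$ with $c=0$, and $j=1$ with $c\le1$. Let $\Gamma_0$ be the initial flatness, $\Gamma_i$ the flatness after $i$ expansions, and $z$ the parameter of the first expansion. An expansion multiplies $S$ by $\sigma(z)=4-\frac94/(1-z+z^2)\le4$, and $\Gamma$ by $2\sigma(z)^{-3/2}$. No expansion precedes the first one, so \eqref{eq:origins} and Lemmas~\ref{lem:history} and~\ref{lem:single} give $-0.18\le z\le2.58$. Moreover $z>\frac32$ only for origin C2.

\emph{Case $z>0.92$.} The next triangle has parameter $z'=1/(2z-\frac12)\in(0,\frac34)$, so $p<0$. We show that it is expanded. If $z<\frac94$, then $e_0(z')<0$. If $z\ge\frac94$, then in the units of the first triangle $g_2^+=g_1\ge4.2z^2-5.2z+0.3>9$, whereas an expansion needs only $\frac12g_1^++g_2^+>1.7$. So $j=2$ and $\Gamma_0\ge1$. Since $\sigma(z)\sigma(z')\le3.56\cdot1.75$, we get $\Gamma_2>0.25$ and $M\le2$.

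\emph{Case $0.08\le z\le0.92$.} Here $\sigma(z)\le1.572$, so $\Gamma_1\ge1.01\,\Gamma_0$ and, if $j=2$, $\Gamma_2\ge0.253\,\Gamma_0$. Lemma~\ref{lem:short} gives $M\le j+c$.

\emph{Case $z<0.08$, $j=2$, $c=0$.} By Lemma~\ref{lem:single} the origin is R2 or C2, so $z\ge-0.06$ and $\sigma(z)\le1.885$. As in Step 3 of Lemma~\ref{lem:run}, the second expansion cannot follow immediately, so its origin is R1 or R2. Let $z'$ be its parameter. If $z'>\frac32$, Lemma~\ref{lem:history} shows that a single move R2 separates the two expansions, so $z'=\frac32-2z$. Thus $-1.15\le z'\le1.62$ and $\sigma(z')\le3.36$. Hence $\Gamma_2>0.25$ and $M\le2$.

\emph{Case $z<0.08$, $j=1$.} If $c=0$, then $\sigma(z)\le2.15$ gives $\Gamma_1>0.6$ and $M=1$.

Let $c=1$, so that $\Gamma_0\ge\frac14$. Then $\Gamma_1>0.2$. Indeed, this follows from $\sigma(z)\le1.82$ if $z\ge-0.03$, and from Lemma~\ref{lem:single} otherwise. If the next move is a contraction, it has $q\ge3$, and $M\le2$ by Lemma~\ref{lem:short}(ii). Otherwise we are in case (a) of Lemma~\ref{lem:single} and \eqref{eq:nocon} holds. With $g_1\le\frac23(e+2z)$ this gives $e\ge1.25$. So $D\ge0.76$, $\Gamma_1>0.26$, and again $M\le2$.
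\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $f^\star>\min f$. Let $V_k$ be the Euclidean area and $c_k$ the credit of the initial triangle of cycle $k$. Let this cycle have $j_k$ expansions and $m_k$ contractions. Its first contraction has cost $m_k+c_{k+1}$. For all large $k$, Proposition~\ref{prop:cycle} gives
\[
\log_2V_{k+1}-c_{k+1}=\log_2V_k+j_k-m_k-c_{k+1}\ge\log_2V_k-c_k .
\]
The credits lie in $\{0,1,2\}$, so $V_k$ is bounded away from zero. This contradicts Proposition~\ref{prop:LRWW}. Hence $f^\star=\min f$, and the three vertices converge to the unique minimizer.
\end{proof}

\section{Discussion}\label{sec:disc}

We have shown that the standard Nelder--Mead method converges in the plane from every initial triangle, on a class of functions that is invariant under affine changes of variables and strictly increasing transformations. The assumption on the Hessian cannot be weakened to strict convexity. The smoothest example in \cite{McK} is $C^2$ and strictly convex, and its Hessian is singular at the nonstationary limit point.

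As in \cite{AH}, invariance reduces convergence to a property of a normalized process. Two things differ. The normalization near a nonstationary point is parabolic rather than homothetic. And the process is deterministic, so a worst-case inequality over cycles takes the place of a drift condition in expectation.

The margin in this inequality is small. Lemma~\ref{lem:run} and Proposition~\ref{prop:cost} balance about $3.46$ expansions against $10/3$ contractions for each halving of the flatness. The proof therefore does not extend automatically to other coefficients, or to the variant that accepts $\x_e$ whenever $f(\x_e)<f_1$.

The theorem gives no rate of convergence. It also makes no claim in dimension three and above. There a reflection no longer preserves the shape of the simplex, and the experiments of \cite{AH} indicate a different behavior in large dimension.

\end{document}
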